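\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Online Spectral Hypergraph Sparsification without the $\log n$ Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an online algorithm that computes an $(\eps,\delta)$-spectral sparsifier of a hypergraph of any rank with
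$O(\eps^{-2}n\log^3(2/\eps)\log(2+\eps W/\delta n))$ hyperedges, where $n$ is the number of vertices and $W$ is the total weight.
The bound of Soma, Tung and Yoshida has $\log n\log r$ in place of $\log^3(2/\eps)$, where $r$ is the rank, and its improvement by Liu and Zhang has $\log n$.
For constant $\eps$ our bound matches the lower bound for ordinary graphs.
The algorithm runs in polynomial time, and its memory does not depend on the length of the stream.
As a consequence, every hypergraph has an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log^3(2/\eps))$ hyperedges, which is linear in $n$.
\end{abstract}

\section{Introduction}
Spectral sparsification, introduced by Spielman and Teng~\cite{ST11}, replaces a graph by a sparse reweighted subgraph with almost the same Laplacian quadratic form.
Batson, Spielman and Srivastava~\cite{BSS12} proved that $O(\eps^{-2}n)$ edges suffice for relative error $\eps$.

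Soma and Yoshida~\cite{SY19} extended the notion to a hypergraph $H=(V,E,w)$ with $|V|=n$ and positive weights. Its \emph{energy} is
\[
 Q_H(x)=\sum_{e\in E}w_eN_e(x)^2,\qquad N_e(x)=\max_{u,v\in e}|x_u-x_v|.
\]
A reweighted subhypergraph $\tilde H$ is an \emph{$(\eps,\delta)$-spectral sparsifier} of $H$ if
\[
 |Q_{\tilde H}(x)-Q_H(x)|\le\eps Q_H(x)+\delta\norm{x}^2\qquad\text{for all }x\in\R^V,
\]
and an \emph{$\eps$-spectral sparsifier} if this holds with $\delta=0$.
Following~\cite{BST19,KKTY21}, Lee~\cite{Lee23} and Jambulapati, Liu and Sidford~\cite{JLS23} obtained $\eps$-spectral sparsifiers with $O(\eps^{-2}n\log n\log r)$ hyperedges, where $r$ is the largest size of a hyperedge.
Liu and Zhang~\cite{LZ26} removed the factor $\log r$ and asked whether $O(\eps^{-2}n)$ is possible.

In the \emph{online} problem the hyperedges arrive one at a time, and the final weight of each, possibly zero, must be fixed on arrival.
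Put $W=\sum_ew_e$ and $\kappa=\eps W/(\delta n)$.
Soma, Tung and Yoshida~\cite{STY24} gave an online algorithm that keeps $O(\eps^{-2}n\log n\log r\log(1+\kappa))$ hyperedges.
The best bound we know of is $O(\eps^{-2}n\log n\log(1+\kappa))$, from~\cite[Section~1.3]{LZ26}.
Both use independent sampling, which needs the factor $\log n$ even to keep a complete graph connected.
For graphs, Cohen, Musco and Pachocki~\cite{CMP20} avoid this factor with matrix barrier functions, but the energy of a hypergraph is not a quadratic form.
Is the factor $\log n$ necessary for hypergraphs?

\subsection{Our Contribution}
We show that it is not, whatever the rank.

\begin{theorem}[Main]\label{thm:main}
There is a randomized online algorithm (Algorithm~\ref{alg:main}), given only $V$, $\eps\in(0,1)$ and $\delta>0$ in advance, such that for every fixed stream the following hold with probability $1-O(1/n)$.
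\begin{itemize}
\item The output is an $(\eps,\delta)$-spectral sparsifier, and its number of hyperedges is
\[
 O\left(\frac{n\log^3(2/\eps)}{\eps^2}\cdot\log\left(2+\frac{\eps W}{\delta n}\right)\right).
\]
\item In the real RAM model, the working memory and the time per hyperedge are polynomial in $n$, $1/\eps$ and $\log(2+\kappa)$.
\end{itemize}
\end{theorem}

\begin{remark}[Lower Bound]
As noted in~\cite{STY24}, the lower bound $\Omega(\eps^{-2}n\log(1+\kappa))$ of~\cite[Theorem~5.1]{CMP20} holds already for graphs.
So for $\kappa\ge1$ our size bound is optimal when $\eps$ is constant, and it is within a factor $O(\log^3(2/\eps))$ in general.
We have not been able to remove that factor.
The bound improves on~\cite{LZ26} when $\log(2/\eps)=o(\log^{1/3}n)$, and for smaller $\eps$ theirs remains the better one.
We also use more memory than the $O(n^2)$ words of~\cite{STY24}.
\end{remark}

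The additive error can be removed if a lower bound on the weights is known.

\begin{corollary}[$\eps$-spectral sparsifier]\label{cor:mult}
If all weights are at least a known $W_{\min}>0$, then with probability $1-O(1/n)$ one can compute online an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log^3(2/\eps)\log(nW/W_{\min}))$ hyperedges.
\end{corollary}

The theorem also improves the offline bound. It answers the question of Liu and Zhang for every fixed $\eps$.

\begin{corollary}[Linear size]\label{cor:offline}
Every weighted hypergraph on $n$ vertices has an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log^3(2/\eps))$ hyperedges.
\end{corollary}

\subsection{Our Techniques}
We first run the algorithm of~\cite{STY24}, and then shrink its output by $O(\log\log n)$ rounds of halving.
A round gives each hyperedge a sign $s_e\in\{-1,0,1\}$ and multiplies its weight by $1+s_e$.
The basic task is to sign a batch of $O(n/\lambda)$ hyperedges of similar weights, with relative error close to $\sqrt\lambda$ and with few zero signs.

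Independent signs fail because some part of the hypergraph will be unlucky.
We therefore maintain a family of inequalities, and set $s_e=0$ whenever a random sign might violate one of them.
This is the freezing idea of Beck~\cite{Beck91}.
As in the work of Bilu and Linial~\cite{BL06}, only connected violations need to be counted.
For freezing to be rare, we must encode each vector $x$, at each precision, so that a symbol costs about $\log(1/\lambda)$ bits rather than $\log n$.
The code must split into local pieces, and decoding $N_e(x)$ must not depend on hyperedges later than $e$.

The code has three ingredients.
First, for most hyperedges the differences $x_u-x_v$ are given by electrical flows in an auxiliary graph, and each such flow is a sum of pieces with growing supports and rapidly shrinking norms.
Second, the perceptron argument~\cite{Nov62} describes the values of all pieces of one size with few symbols.
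Third, large hyperedges destroy locality, since one hyperedge may meet very many pieces.
We read the small pieces at a vertex of high degree only when it is pointed out by one of a few extra symbols.
These symbols play the role of fingerprints in the container method~\cite{BMS15,SaT15}.

\subsection{Related Work}
Bansal, Svensson and Trevisan~\cite{BST19} combined halving with the local lemma to obtain sparsifiers whose error is additive in the degrees.
Localization of electrical flows was studied by Schild, Rao and Srivastava~\cite{SRS18}. We need a different form of it, which is online and has no dependence on $n$.
Reis and Rothvoss~\cite{RR26} recently obtained linear-size $\ell_1$ sparsifiers in the offline setting.

Khanna, Li and Putterman~\cite{KLP25} and Cohen-Addad, Woodruff, Xie and Zhou~\cite{CWXZ25} reduced the memory needed for online hypergraph sparsification. Their size bounds retain the factor $\log n$.
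Goranci et al.~\cite{GKPZZ26} showed that online leverage score sampling of matrix rows tolerates adaptively chosen streams. Here, as in~\cite{STY24}, the stream is fixed in advance.

\section{Preliminaries}

\subsection{Notations}
Norms are Euclidean, $\chi_u$ is a standard basis vector, and $t_+=\max(t,0)$.
We write $[t]_\tau=t\cdot\one[|t|>\tau]$.
A hyperedge is identified with its position in its stream.
We assume $n\ge3$ and put $\eta=\delta/\eps$ and $Q_H^\eta(x)=Q_H(x)+\eta\norm x^2$, so that $\kappa=W/(\eta n)$.
Sums over $\rho$ range over all $2^k$ with $k\in\mathbb Z$. We often use
\begin{equation}\label{eq:dyadic}
 \sum_\rho\rho^2\,\one[\rho\le t]\le2t^2\qquad(t\ge0).
\end{equation}

\subsection{Known Results}
We use two earlier theorems. The first is stated with the trivial bound $r\le n$.

\begin{theorem}[{\cite[Theorem~1.1]{STY24}}]\label{thm:sty}
There is an online algorithm with $O(n^2)$ memory that, with probability $1-O(1/n)$, outputs an $(\eps,\delta)$-spectral sparsifier with $O(\eps^{-2}n\log^2n\log(2+\kappa))$ hyperedges.
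\end{theorem}

In a multigraph with Laplacian $L$, the \emph{effective resistance} between $u$ and $v$ is $b^\top L^\dagger b$, where $b=\chi_u-\chi_v$. It is infinite if $u$ and $v$ are in different components, and adding edges cannot increase it.

\begin{theorem}[{\cite[Main Theorem]{AALG18}}]\label{thm:aalg}
Every multigraph with $n$ vertices and $m\ge1$ edges has a vertex partition such that at least half of the edges lie inside parts, and all effective resistances in the subgraph induced by each part are $O(n/m)$.
\end{theorem}

\subsection{Circuits}
Our decoder will be a \emph{circuit}, by which we mean a finite directed acyclic graph whose arcs are labelled \emph{waking} or \emph{passive}.
Some nodes without incoming arcs are \emph{inputs}, and each input $\sigma$ has a \emph{rate} $q_\sigma\in(0,1/10]$.
An \emph{assignment} $X$ gives an integer value $X_\sigma$ to each input.
An input is \emph{awake} if its value is nonzero.
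Any other node is awake if it receives a waking arc from a node with nonzero value, and in that case its value is a fixed, efficiently computable function of the values of its parents.
A node that is not awake has value $0$.

Let $\key(\nu)$ be the set of inputs from which the node $\nu$ can be reached along waking arcs, including $\nu$ itself if it is an input.
Let $\key^+(\nu)$ be the union of $\key(\nu)$ and the sets $\key(\nu')$ over all $\nu'$ joined to $\nu$ by a passive arc in either direction.
Each node has a \emph{price} $a_\nu$, and we require
\begin{equation}\label{eq:price}
 a_\nu\ge12\sum_{\sigma\in\key^+(\nu)}q_\sigma.
\end{equation}
The \emph{cost} of an assignment is
\[
 \omega(X)=\sum_\sigma|X_\sigma|\log(1/q_\sigma)+\sum_{\nu\text{ awake}}a_\nu.
\]

Given $X$, form a graph on the awake nodes from the arcs whose tail has nonzero value, ignoring directions.
Its connected components are the \emph{components} of $X$, and $X$ is \emph{connected} if it has exactly one.

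\begin{lemma}[Splitting]\label{lem:split}
Let $X_i$ agree with $X$ on the inputs in the $i$-th component of $X$ and vanish elsewhere.
Under $X_i$ the awake nodes are exactly those of that component, and they have the same values as under $X$.
In particular $X_i$ is connected and $\omega(X)=\sum_i\omega(X_i)$.
\end{lemma}
\begin{proof}
Use induction in topological order.
A node in the component has all its nonzero parents in the component, so it sees the same values under $X_i$.
A node outside the component has no nonzero waking parent inside it, so it is not awake under $X_i$.
\end{proof}

A \emph{growing circuit} is a sequence $\mathcal C_1\subseteq\mathcal C_2\subseteq\cdots$ in which every node is added together with all its incoming arcs, its rate and its price.
Step $t$ may add one designated \emph{output} node $o_t$, and all outputs have the same price $a$.
Let $\omega_t$ be the cost in $\mathcal C_t$. Let $\mathcal X_t$ be the set of connected assignments of $\mathcal C_t$ under which $o_t$ is awake, which is empty if there is no $o_t$.
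The next lemma is in the spirit of the polymer estimates of Koteck\'y and Preiss~\cite{KP86}.

\begin{lemma}[Counting connected assignments]\label{lem:kraft}
For all $t$ and $e$,
\[
 \sum_{X\in\mathcal X_t}\exp(-\omega_t(X))\le a,\qquad
 \sum_{t\ge e}\ \sum_{X\in\mathcal X_t:\ o_e\text{ awake}}\exp(-\omega_t(X))\le1.
\]
Moreover, the $X\in\mathcal X_t$ with $\omega_t(X)\le\bar\omega$ can be listed in time polynomial in $\exp(\bar\omega)$ and the size of $\mathcal C_t$.
\end{lemma}
\begin{proof}
Let $X^*$ be a random assignment with independent entries, where $\Pr[X^*_\sigma=k]=q_\sigma^{|k|}$ for $k\ne0$.
Then $\Pr[X^*_\sigma=0]\ge1-3q_\sigma\ge\exp(-6q_\sigma)$, and each output is awake with probability at most $a/4$ by~\eqref{eq:price}.

For $X\in\mathcal X_t$, let $S(X)$ be the union of $\key^+(\nu)$, taken in $\mathcal C_t$, over the awake nodes $\nu$.
Let $\mathcal A_X$ be the event that $X^*$ and $X$ agree on $S(X)$. By~\eqref{eq:price},
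\begin{equation}\label{eq:event}
 \exp(-\omega_t(X))\le\Pr[\mathcal A_X]\exp\Big(-\frac12\sum_{\nu\text{ awake under }X}a_\nu\Big).
\end{equation}
Call $\nu$ \emph{determined} if $\key(\nu)\subseteq S(X)$.
Waking parents of determined nodes are determined, and so are passive neighbours of nodes awake under $X$.
By induction, on $\mathcal A_X$ every determined node has the same status and value under $X^*$ as under $X$.
All parents of a node awake under $X$ are determined, and so are all children of a node that is nonzero under $X$.
Hence on $\mathcal A_X$ the component of $o_t$ under $X^*$ in $\mathcal C_t$ is the set of nodes awake under $X$.

For fixed $t$ the events $\mathcal A_X$ are therefore disjoint, and each implies that $o_t$ is awake. This gives the first inequality.
For the second, fix $X^*$ and consider the times $t$ at which $o_t$ and $o_e$ lie in the same component in $\mathcal C_t$.
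At the $k$-th such time the component contains at least $k$ outputs.
By~\eqref{eq:event}, the double sum is at most $(a/4)\sum_{k\ge1}\exp(-ak/2)\le1$.

For the listing, reveal the entries of $X^*$ on demand.
To evaluate a node, evaluate its waking parents and, if it is awake, its passive parents.
Starting from $o_t$, search its component, evaluating the children of each nonzero node found.
On $\mathcal A_X$ this evaluates only determined nodes.
So each $X$ of cost at most $\bar\omega$ is found at a leaf of this decision tree that is reached with probability at least $\exp(-\bar\omega)$.
At each depth, at most $\exp(\bar\omega)$ vertices of the tree are reached with that probability, and we visit them all.
\end{proof}

\section{Algorithm Description}
The following lemma is our main technical result. It involves no randomness, and it is proved in Appendix~\ref{app:encoding}.

\begin{lemma}[Encoding]\label{lem:encoding}
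There is an absolute integer constant $C_0$ such that the following holds whenever $1/\lambda$ is a sufficiently large integer. Put $m_*=C_0n/\lambda$.
A deterministic online procedure reads at most $2m_*$ unweighted hyperedges on at most $n+1$ vertices, in time polynomial in $n$ and the number read.
It declares each hyperedge \emph{regular} or \emph{irregular}, and it builds a growing circuit with an output $\hat N_e$ for each regular $e$. The price of the outputs is at most $\lambda^2$.
\begin{enumerate}
\item[(a)] At most $m_*/10$ hyperedges are irregular. If the sequence starts with $2/\lambda$ parallel edges from one vertex to each other vertex, then only $O(\lambda n)$ of the later hyperedges are irregular.
\item[(b)] Let $x$ be any vector and let $Q=\sum_eN_e(x)^2$ over the whole sequence. There are numbers $N'_e\ge0$ for the regular $e$, with $\sum_e(N'_e-N_e(x))^2=O(\lambda)Q$, and assignments $X_\rho$ such that
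\[
 |\rho\hat N_e(X_\rho)-N'_e|\le80\rho,\qquad \hat N_e(X_\rho)=0\ \text{ if }N'_e<\rho,\qquad
 \sum_\rho\rho^2\omega(X_\rho)=O(\lambda\log^2(1/\lambda))\,Q.
\]
\end{enumerate}
\end{lemma}

For a small accuracy parameter $\zeta>0$, define
\[
 \lambda(\zeta)=1/\lceil\zeta^{-2}\log^3(1/\zeta)\rceil,\qquad m_*(\zeta)=C_0n/\lambda(\zeta),\qquad\alpha=\zeta/\log(1/\zeta).
\]
Algorithm~\ref{alg:halve} signs one batch. It compares the decoded values at two consecutive precisions through the following \emph{linked circuit}.
Take two disjoint copies of the circuit of Lemma~\ref{lem:encoding}, with outputs $\hat N_e^{(1)}$ and $\hat N_e^{(2)}$.
For each regular hyperedge $e$ of the batch add a node $o_e$, with waking arcs from these two nodes and with value
\[
 v_e=\alpha w_e\left(\tfrac14(\hat N_e^{(2)})^2-(\hat N_e^{(1)})^2\right)\one[\hat N_e^{(1)}\le1/\zeta].
\]
For all other $e$ put $v_e=0$.
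The nodes $o_e$ are the outputs of the linked circuit. Their price is twice that of the old outputs, so~\eqref{eq:price} still holds.
A pair $(X,X')$ of assignments has cost at most $3\omega(X)+3\omega(X')$ in the linked circuit.

\begin{algorithm}[ht]\caption{Halving a Batch}\label{alg:halve}
\textbf{Input:} $\zeta$ and a stream of at most $m_*(\zeta)$ hyperedges with weights in $[1,2]$.\\
\textbf{Initialization:} start the procedure of Lemma~\ref{lem:encoding} with $\lambda=\lambda(\zeta)$. If the batch is \emph{grounded}, first feed the procedure $2/\lambda$ dummy edges from a new vertex to each vertex of $V$. Dummy edges have sign $0$ and are not output.\\
\textbf{For} each hyperedge $t$ of the batch
\begin{enumerate}
\item Feed $t$ to the procedure and extend the linked circuit.
\item Call $X\in\mathcal X_t$ a \emph{witness} if
$\big|\sum_{e<t}s_ev_e(X)\big|+|v_t(X)|>\sum_{e\le t}v_e(X)^2+2\omega_t(X)$.
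\item If $t$ is irregular or a witness exists, set $s_t=0$. Otherwise choose $s_t\in\{-1,1\}$ uniformly at random.
\item Output $t$ with weight $(1+s_t)w_t$.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[ht]\caption{Online Sparsification by Repeated Halving}\label{alg:main}
\textbf{Input:} $V$, $\eps$, $\delta$ and a stream of hyperedges. Let $c>0$ be a small absolute constant, $I=\lceil4\log\log n\rceil$ and $\zeta_i=c\eps/i^2$.\\
Each arriving hyperedge passes at once through the following stages, and is discarded if its weight becomes zero.
\begin{enumerate}
\item \emph{Sampling.} Apply Theorem~\ref{thm:sty} with parameters $(c\eps,c\delta)$.
\item \emph{Rounds $i=I,I-1,\dots,1$.} A hyperedge entering round $i$ belongs to \emph{class} $k\in\mathbb Z$ if its weight is in $[2^k,2^{k+1})\cdot\eta\lambda(\zeta_i)$. Put $\zeta_{i,k}=\zeta_i$ for $k\ge0$ and $\zeta_{i,k}=\zeta_i/k^2$ for $k<0$.
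Cut the stream of class $k$ into consecutive batches of $m_*(\zeta_{i,k})$ hyperedges.
Run Algorithm~\ref{alg:halve} on each batch with parameter $\zeta_{i,k}$, measuring weights in units of $2^k\eta\lambda(\zeta_i)$.
The first batch of each class $k<0$ is grounded.
\end{enumerate}
\end{algorithm}

We first analyze the algorithm with an exact search for witnesses. Section~\ref{sec:time} makes the search efficient.
Note that the circuit of a batch depends only on the hyperedges of that batch, and not on the signs that they receive.

\section{Analyzing the Approximation Error}
With an exact search, the error bound for a batch holds for every outcome of the random choices.

\begin{lemma}[Invariant]\label{lem:invariant}
After step $t$ of Algorithm~\ref{alg:halve}, every assignment $X$ of the linked circuit satisfies
\[
 \Big|\sum_{e\le t}s_ev_e(X)\Big|\le\sum_{e\le t}v_e(X)^2+2\omega_t(X).
\]
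\end{lemma}
\begin{proof}
Use induction on $t$. By Lemma~\ref{lem:split} and the triangle inequality we may assume that $X$ is connected.
If $s_tv_t(X)=0$, the left side is unchanged at step $t$ and the right side does not decrease.
Otherwise $X\in\mathcal X_t$ and $X$ is not a witness, which gives the inequality.
\end{proof}

\begin{lemma}[Error of a batch]\label{lem:batch-error}
For all $x\in\R^V$ we have $|\sum_es_ew_eN_e(x)^2|=O(\zeta)Q$. Here $Q=\sum_eN_e(x)^2$ over the batch, plus $(2/\lambda)\norm x^2$ if the batch is grounded.
\end{lemma}
\begin{proof}
Give the new vertex, if there is one, the value $0$, and apply Lemma~\ref{lem:encoding}(b).
Since $\lambda\le\zeta^2$, the Cauchy--Schwarz inequality gives $\sum_e|N_e'^2-N_e(x)^2|=O(\zeta)Q$ over the regular $e$.
So it suffices to bound $\sum_es_ew_eN_e'^2$.

Fix a regular $e$ of the batch, and write $n_\rho=\rho\hat N_e(X_\rho)$ and $v_e^\rho=v_e(X_\rho,X_{\rho/2})$. Then
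\[
 \rho^2v_e^\rho=\alpha w_e\,(n_{\rho/2}^2-n_\rho^2)\,\one[n_\rho\le\rho/\zeta].
\]
If $N'_e=0$, all these terms vanish. Suppose $N'_e>0$.
The inequality $n_\rho>\rho/\zeta$ holds for small $\rho$ and fails for large $\rho$.
If it holds for $\rho$ then it holds for $\rho/2$, because $|n_\rho-n_{\rho/2}|\le120\rho$ and $\zeta$ is small.
Let $\rho_*$ be the largest $\rho$ for which it holds. Then $\rho_*\le2\zeta N'_e$, and the sum telescopes:
\[
 \frac1\alpha\sum_\rho\rho^2v_e^\rho=w_en_{\rho_*}^2=(1\pm O(\zeta))\,w_eN_e'^2.
\]
A nonzero term requires $\zeta N'_e/2\le\rho\le2N'_e$, and then $|\rho v_e^\rho|=O(\alpha N'_e)$.
Hence $\sum_\rho\rho^2(v_e^\rho)^2=O(\alpha^2\log(1/\zeta))N_e'^2$.

Apply Lemma~\ref{lem:invariant} to $(X_\rho,X_{\rho/2})$, multiply by $\rho^2/\alpha$, and sum over $\rho$. We get
\[
 \Big|\sum_es_ew_eN_e'^2\Big|=O\left(\zeta+\alpha\log(1/\zeta)+\frac{\lambda\log^2(1/\lambda)}{\alpha}\right)Q=O(\zeta)Q.\qedhere
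\]
\end{proof}

\begin{lemma}[Total error]\label{lem:error}
If the sampling stage succeeds, then the output $H'$ of every stage satisfies $|Q_{H'}-Q_H|\le\eps Q_H^\eta$, and its total weight is $O(W+\eta n)$.
\end{lemma}
\begin{proof}
Let $H_i$ be the input of round $i$. Summing Lemma~\ref{lem:batch-error} over the batches, the round changes the energy at $x$ by at most
\[
 O(\zeta_i)\left(Q_{H_i}(x)+\eta\norm x^2\sum_{k<0}2^k\frac{\lambda(\zeta_i)}{\lambda(\zeta_{i,k})}\right)=O(\zeta_i)\,Q^\eta_{H_i}(x),
\]
since the ratio is $O(|k|^7)$. So round $i$ multiplies $Q^\eta$ by $1\pm O(\zeta_i)$, and sampling multiplies it by $1\pm c\eps$.
As $\sum_i\zeta_i\le2c\eps$, the first claim holds for small $c$.
For uniformly random $x\in\{0,1\}^V$, the expected energy of a hypergraph lies between half its total weight and its total weight.
Averaging $Q_{H'}\le2Q_H^\eta$ over such $x$ gives the second claim.
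\end{proof}

\section{Bounding the Sample Size}
We show that witnesses are rare, so that a batch loses almost half of its regular hyperedges.

\begin{lemma}[Size of a batch]\label{lem:batch-size}
Suppose that a batch has $m$ hyperedges, of which $m_{\rm irr}$ are irregular.
Then Algorithm~\ref{alg:halve} keeps at most $(m+m_{\rm irr})/2+T$ of them, where the random variable $T$ satisfies $\E T\le m/100$ and $\Var T\le4m$.
\end{lemma}
\begin{proof}
For $X\in\mathcal X_t$ write $v_e=v_e(X)$, $\omega=\omega_t(X)$ and $\Sigma=\sum_{e<t}v_e^2$. Define
\[
 U^\pm_{t,X}=\exp\left(\tfrac14-2\omega-\tfrac12\Sigma\right)\prod_{e<t}\frac{\exp(\pm s_ev_e)}{\cosh(s_ev_e)}.
\]
If $X$ is a witness, then $|\sum_{e<t}s_ev_e|>\Sigma+2\omega-\frac14$, because $|v_t|\le v_t^2+\frac14$.
Since $\cosh v\le\exp(v^2/2)$, one of $U^\pm_{t,X}$ is then at least $1$.
So the number of regular hyperedges with sign $0$ is at most $U=\sum_t\sum_{X\in\mathcal X_t}(U^+_{t,X}+U^-_{t,X})$.

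The value $|s_e|$ is determined by the earlier signs. Given those signs, the $e$-th factor of the product has mean $1$ and second moment at most $1+\tanh^2v_e\le\exp(v_e^2)$. Therefore
\begin{equation}\label{eq:moment}
 \E U^\pm_{t,X}\le\big(\E(U^\pm_{t,X})^2\big)^{1/2}\le\exp\left(\tfrac14-2\omega_t(X)\right).
\end{equation}
Lemma~\ref{lem:kraft} gives $\E U\le6\lambda^2m$.
Two terms of $U$ are uncorrelated unless some output $o_e$ is awake under both assignments, because otherwise their product again consists of factors with conditional mean $1$.
For the other pairs we use Cauchy--Schwarz and~\eqref{eq:moment}. By the second inequality of Lemma~\ref{lem:kraft},
\[
 \Var U\le\sum_e\Bigg(\sum_{t\ge e}\ \sum_{X\in\mathcal X_t:\ o_e\text{ awake}}2\exp\left(\tfrac14-\omega_t(X)\right)\Bigg)^2\le7m.
\]
The number of hyperedges kept is $\frac12(m+\#\{e:s_e=0\}+\sum_es_e)$, and $\sum_es_e$ has mean $0$ and variance at most $m$.
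So we may take $T=\frac12(U+\sum_es_e)$.
\end{proof}

\begin{lemma}[Number of hyperedges]\label{lem:size}
With probability $1-O(1/n)$, Algorithm~\ref{alg:main} outputs $O(\eps^{-2}n\log^3(2/\eps)\log(2+\kappa))$ hyperedges.
\end{lemma}
\begin{proof}
Assume that sampling succeeds, and condition on the input of round $i$. Let it have $m$ hyperedges. We count the irregular ones by Lemma~\ref{lem:encoding}(a).
\begin{itemize}
\item A batch that is not first in its class is preceded by a full batch. So such batches contain at most $m/10$ irregular hyperedges in total.
\item The first batches of the classes $k<0$ contain $\sum_{k<0}O(\lambda(\zeta_{i,k})n)=O(n)$ irregular hyperedges.
\item By Lemma~\ref{lem:error}, class $k\ge0$ has $O((1+\kappa)2^{-k})\,m_*(\zeta_i)$ hyperedges. So the first batches of these classes contain $O(m_*(\zeta_i)\log(2+\kappa))$ hyperedges altogether.
\end{itemize}
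Let $M_i=Cm_*(\zeta_i)\log(2+\kappa)$ for a large constant $C$.
The batches of the round use independent randomness.
By Lemma~\ref{lem:batch-size}, the round keeps at most $0.56m+M_i+T'$ hyperedges, where $\E T'=0$ and $\Var T'\le4m$.
By Chebyshev's inequality, it keeps at most $0.6m+2M_i$ except with probability $4m/(0.04m+M_i)^2\le25/M_i$.
These probabilities sum to $O(1/n)$. If no round fails, the final size is at most
\[
 0.6^I\cdot O(\eps^{-2}n\log^2n\log(2+\kappa))+2\sum_{i\ge1}0.6^{i-1}M_i.
\]
The claim follows from $0.6^I\log^2n\le1$ and $m_*(\zeta_i)=O(i^7\eps^{-2}n\log^3(2/\eps))$.
\end{proof}

\subsection{Time and Memory}\label{sec:time}
At step $t$ of the $b$-th batch opened in round $i$, we search only for witnesses of cost at most $\bar\omega=\log(n(ibt)^2)$.
By~\eqref{eq:moment} and Lemma~\ref{lem:kraft}, the exact algorithm has a more expensive witness at this step with probability at most $3\exp(-\bar\omega)$.
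Summing over $i$, $b$ and $t$, the two versions coincide with probability $1-O(1/n)$.
By Lemmas~\ref{lem:kraft} and~\ref{lem:encoding}, the rounds then use time and memory polynomial in $n$ and the number of hyperedges that survive sampling.
The sampling stage solves one convex program with $O(n^2)$ variables per hyperedge.
Together with Lemmas~\ref{lem:error} and~\ref{lem:size}, this proves Theorem~\ref{thm:main}.

\paragraph{Proof of Corollary~\ref{cor:mult}.}
Neither $Q_H$ nor $Q_{\tilde H}$ changes when a constant is added to $x$ on a component of $H$, so assume that $x$ has mean zero on every component.
Two vertices of a component are joined by a path of fewer than $n$ hyperedges. By Cauchy--Schwarz, $x_u^2\le nQ_H(x)/W_{\min}$ for every $u$.
Thus $\delta\norm x^2\le\eps Q_H(x)$ for $\delta=\eps W_{\min}/n^2$. With this $\delta$, Theorem~\ref{thm:main} gives a $2\eps$-spectral sparsifier, and $\kappa=nW/W_{\min}$. Finally, rescale $\eps$. \qed

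\paragraph{Proof of Corollary~\ref{cor:offline}.}
Adding isolated vertices, we may assume that $n$ exceeds any given constant.
Let $W_{\min}$ be the least weight and $p=\lceil\log(nW/W_{\min})\rceil$.
Apply Corollary~\ref{cor:mult} to the stream $H,2H,\dots,2^{p-1}H$, where $2^iH$ is $H$ with its weights multiplied by $2^i$.
It keeps $O(\eps^{-2}n\log^3(2/\eps)\,p)$ hyperedges.
Choose $i\in\{0,\dots,p-1\}$ uniformly, and let $\tilde H_i$ consist of the hyperedges kept from $2^iH$.
With probability at least $1/2-O(1/n)$, it has $O(\eps^{-2}n\log^3(2/\eps))$ hyperedges, and the guarantee holds for the two prefixes ending just before and just after $2^iH$.
These prefixes have energies $(2^i-1)Q_H$ and $(2^{i+1}-1)Q_H$.
Subtracting, we see that $2^{-i}\tilde H_i$ is a $3\eps$-spectral sparsifier of $H$. Rescale $\eps$. \qed

\section{Conclusion}
For constant $\eps$, hypergraphs of any rank can be sparsified to the same order of size as graphs, both online and offline.
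The main remaining question is the exact dependence on $\eps$.

\begin{question}
Is there an online algorithm that keeps $O(\eps^{-2}n\log(2+\kappa))$ hyperedges?
\end{question}

By the proof of Corollary~\ref{cor:offline}, this would give the offline bound $O(\eps^{-2}n)$.
Our three logarithms come from the cost of a symbol, from the number of precisions at which one coordinate is charged, and from the sum over precisions in Lemma~\ref{lem:batch-error}.

\begin{question}
Can the size bound of Theorem~\ref{thm:main} be attained against an adaptive adversary, or with the small memory of~\cite{KLP25,CWXZ25}?
\end{question}

\begin{thebibliography}{99}
\bibitem{AALG18} V.~L. Alev, N.~Anari, L.~C. Lau, and S.~Oveis Gharan. Graph clustering using effective resistance. In \emph{ITCS}, 2018. arXiv:1711.06530.
\bibitem{BMS15} J.~Balogh, R.~Morris, and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.}, 28, 2015.
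\bibitem{BST19} N.~Bansal, O.~Svensson, and L.~Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. In \emph{FOCS}, 2019.
\bibitem{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41, 2012.
\bibitem{Beck91} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms}, 2, 1991.
\bibitem{BL06} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 26, 2006.
\bibitem{CMP20} M.~B. Cohen, C.~Musco, and J.~Pachocki. Online row sampling. \emph{Theory Comput.}, 16, 2020.
\bibitem{CWXZ25} V.~Cohen-Addad, D.~P. Woodruff, S.~Xie, and S.~Zhou. Nearly space-optimal graph and hypergraph sparsification in insertion-only data streams. arXiv:2510.18180, 2025.
\bibitem{GKPZZ26} G.~Goranci, R.~Kyng, M.~Probst Gutenberg, Y.~Zhao, and G.~Z\"ocklein. An online sparsification algorithm from the book. arXiv:2607.23098, 2026.
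\bibitem{JLS23} A.~Jambulapati, Y.~P. Liu, and A.~Sidford. Chaining, group leverage score overestimates, and fast spectral hypergraph sparsification. In \emph{STOC}, 2023.
\bibitem{KKTY21} M.~Kapralov, R.~Krauthgamer, J.~Tardos, and Y.~Yoshida. Spectral hypergraph sparsifiers of nearly linear size. In \emph{FOCS}, 2021.
\bibitem{KLP25} S.~Khanna, H.~Li, and A.~Putterman. Near-optimal linear sketches and fully-dynamic algorithms for hypergraph spectral sparsification. In \emph{STOC}, 2025. arXiv:2502.03313.
\bibitem{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.}, 103, 1986.
\bibitem{Lee23} J.~R. Lee. Spectral hypergraph sparsification via chaining. In \emph{STOC}, 2023.
\bibitem{LZ26} C.~Liu and Y.~Zhang. Rank-independent spectral hypergraph sparsification via global-dictionary chaining. arXiv:2607.09074, 2026.
\bibitem{Nov62} A.~B.~J. Novikoff. On convergence proofs on perceptrons. In \emph{Symposium on the Mathematical Theory of Automata}, 1962.
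\bibitem{RR26} V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.
\bibitem{SaT15} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.}, 201, 2015.
\bibitem{SRS18} A.~Schild, S.~Rao, and N.~Srivastava. Localization of electrical flows. In \emph{SODA}, 2018. arXiv:1708.01632.
\bibitem{STY24} T.~Soma, K.~C. Tung, and Y.~Yoshida. Online algorithms for spectral hypergraph sparsification. In \emph{IPCO}, 2024. arXiv:2310.02643.
\bibitem{SY19} T.~Soma and Y.~Yoshida. Spectral sparsification of hypergraphs. In \emph{SODA}, 2019.
\bibitem{ST11} D.~A. Spielman and S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.}, 40, 2011.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:encoding}}\label{app:encoding}
The construction has \emph{levels} $j=0,\dots,J$, with parameters
\[
 \Lambda_j=\lambda^{-2^j},\qquad\beta_j=\Lambda_j^{-2}=\Lambda_{j+1}^{-1},\qquad\gamma_j=\beta_j^4,\qquad\theta_j=10^{-j}.
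\]
Here $J$ is the least index with $\Lambda_J\ge2m_*$, so $J=O(\log\log n)$.
We fix absolute integer constants $c_0,c_1,c_2$ in this order. The exponent in $\Lambda_j^{O(1)}$ may depend on $c_0$ and $c_1$, but never on $c_2$.
Note that $\Lambda_{j+1}$ and $\theta_j^{-1}$ are $\Lambda_j^{O(1)}$.

\subsection{The Auxiliary Graph}
Every hyperedge $e$ adds one edge $f_e\subseteq e$ to an auxiliary multigraph.
Let $G_e$ be this graph just before $e$ arrives. Let $L_e$ be its Laplacian and $R_e$ its effective resistance.
Let $D_e$ be the diagonal matrix with $D_e(u)=1+\deg_{G_e}(u)$, and put
\[
 A^j_e=L_e+\gamma_jD_e,\qquad R^j_e(u,v)=(\chi_u-\chi_v)^\top(A^j_e)^{-1}(\chi_u-\chi_v).
\]
Call $e$ \emph{tame} if all $u,v\in e$ satisfy
\begin{equation}\label{eq:tame}
 R_e(u,v)\le\lambda\qquad\text{and}\qquad R_e(u,v)-R^j_e(u,v)\le\beta_j\quad\text{for all }j.
\end{equation}
If $e$ is not tame, $f_e$ is a pair violating~\eqref{eq:tame}.
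If $e$ is tame, we choose a \emph{center} $c_e\in e$ as described in Section~\ref{sec:windows}, and $f_e$ is any pair in $e$ that contains $c_e$.

\begin{lemma}\label{lem:tame}
The number of edges $f_e$ violating the first condition of~\eqref{eq:tame} is $O(n/\lambda)$, with a constant independent of $C_0$. The number of other hyperedges that are not tame is $O(\lambda n)$.
\end{lemma}
\begin{proof}
Let $F$ be the multiset of edges of the first kind, and apply Theorem~\ref{thm:aalg} to $F$.
Take a part that contains an edge, and let $f$ be the latest edge in it.
Within the part, the ends of $f$ have resistance more than $\lambda$ without $f$, and hence more than $\lambda/2$ with $f$. So $|F|=O(n/\lambda)$.

Now fix $j$, write $\gamma=\gamma_j$, and let $D$ be the final value of $D_e$. Then $\tr D=O(n/\lambda)$.
For a graph $G$ put
\[
 \Psi(G)=\sum_\mu\log(1+\gamma/\mu)\ge0,
\]
where $\mu$ runs over the positive eigenvalues of $D^{-1/2}L_GD^{-1/2}$.
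Let $F_0$ be the forest of those $f_e$ that join two components of $G_e$.
Start from $F_0$ and insert the other edges in order of arrival.
Later edges of $F_0$ are bridges, so when $f_e=uv$ is inserted its resistance is $R=R_e(u,v)$.
By the matrix determinant lemma, $\Psi$ decreases by $\log\frac{1+R}{1+R'}$, where
\[
 R'=(\chi_u-\chi_v)^\top(L_{F_0\cup G_e}+\gamma D)^{-1}(\chi_u-\chi_v)\le R^j_e(u,v)\le R.
\]
If $R\le\lambda$ and $f_e$ violates~\eqref{eq:tame} at level $j$, the decrease is at least $\beta_j/2$.

It remains to bound $\Psi(F_0)$. Consider one tree of $F_0$, and let $M$ be the sum of $D(u)$ over its vertices.
An Euler tour with pauses gives a sequence of $N\le3M$ vertices in which consecutive terms are equal or adjacent, each tree edge is used at most twice, and each $u$ occurs at least $D(u)$ times.
Pull vectors back along this sequence to a path on $N$ vertices.
By the Courant--Fischer theorem, the $k$-th positive eigenvalue for the tree is at least half that of the path, and so at least $2k^2/N^2$.
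The tree thus contributes at most $\int_0^\infty\log(1+\gamma N^2/(2k^2))\,dk=\pi N\sqrt{\gamma/2}\le7M\sqrt\gamma$.
Hence there are at most $14\sqrt{\gamma_j}\tr D/\beta_j=14\beta_j\tr D$ violations at level $j$. These bounds sum to $O(\lambda n)$.
\end{proof}

\subsection{Local Flows}
Orient the auxiliary edges arbitrarily. For a function $\phi$ on the vertices, let $\nabla_e\phi$ be the vector indexed by all auxiliary edges that holds the differences of $\phi$ on the edges of $G_e$ and is zero elsewhere.
For the vector $x$ of the lemma, let $z$ hold the differences of $x$ on all auxiliary edges. Then $\norm z^2\le Q$.

Put $\phi^j_{u,e}=(A^j_e)^{-1}\chi_u$. The maximum principle, and summing the equations $A^j_e\phi^j_{u,e}=\chi_u$, give
\begin{equation}\label{eq:mass}
 0\le\phi^j_{u,e}(y)\le\phi^j_{u,e}(u),\qquad\sum_yD_e(y)\phi^j_{u,e}(y)=1/\gamma_j.
\end{equation}
The matrices $A^j_e$ increase with $e$, so $\phi^j_{u,e}(u)$ is nonincreasing and lies in $(0,1/\gamma_j]$.

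A \emph{$j$-version} of $u$ is a maximal interval of times $e$ on which $\lceil\phi^i_{u,e}(u)/\beta_i\rceil$ is constant for all $i\le j$.
Each vertex has at most $\Lambda_j^{11}$ $j$-versions.
For $j\ge1$, each $j$-version $\nu$ lies inside a $(j-1)$-version $\nu^-$.
If $\nu$ starts at time $s$, define
\[
 \psi_\nu=\nabla_s(\phi^j_{u,s}-\beta_j)_+,\qquad\Delta_\nu=\psi_\nu-\psi_{\nu^-},
\]
where $\psi_{\nu^-}=0$ for $j=0$.
We write $\psi^j_{u,e}$ and $\Delta^j_{u,e}$ for the vectors of the $j$-version of $u$ that contains $e$, and we put $\psi^{-1}_{u,e}=0$.

\begin{lemma}\label{lem:flows}
The following hold for a suitable constant $c_0$.
\begin{enumerate}
\item[(i)] If $e$ is tame and $u,v\in e$, there is a vector $\pi$ with $\ip\pi z=x_u-x_v$ and $\norm{\pi-(\psi^j_{u,e}-\psi^j_{v,e})}\le5\Lambda_{j+1}^{-1/2}$ for $-1\le j\le J$. Consequently $\norm{\Delta^j_{u,e}-\Delta^j_{v,e}}\le10\Lambda_j^{-1/2}$.
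\item[(ii)] For a $j$-version $\nu$, the norm and the support size of $\psi_\nu$ are at most $\Lambda_j^{c_0}$. Each coordinate is in the support of $\psi_\nu$ for at most $\Lambda_j^{c_0}$ $j$-versions $\nu$, counted over all vertices.
\item[(iii)] If $\psi^j_{u,e}\ne0$, then $D_e(u)\le\Lambda_j^{10}$. Each coordinate is in the support of $\psi^j_{c_e,e}$ for at most $\Lambda_j^{c_0+10}$ tame hyperedges $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $j$ where possible.

(i) Let $b=\chi_u-\chi_v$ and $\pi=\nabla_eL_e^\dagger b$. Then $\ip\pi z=x_u-x_v$ and $\norm\pi^2=R_e(u,v)\le\lambda$, which is the case $j=-1$.
For $j\ge0$, let $\varphi=A_e^{-1}b=\phi_{u,e}-\phi_{v,e}$. Then
\[
 \norm{\pi-\nabla_e\varphi}^2=R_e(u,v)-2b^\top\varphi+\varphi^\top L_e\varphi\le R_e(u,v)-R^j_e(u,v)\le\beta.
\]
Let $s$ be the start of the current version of $u$, and write $\phi_s=\phi_{u,s}$ and $\phi_e=\phi_{u,e}$. Then
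\[
 \norm{\nabla_e\phi_e-\nabla_s\phi_s}^2\le(\phi_e-\phi_s)^\top A_s(\phi_e-\phi_s)+\phi_e^\top(A_e-A_s)\phi_e=\phi_s(u)-\phi_e(u)\le\beta.
\]
Next, $\nabla_s\phi_s-\psi_{u,e}=\nabla_s\bar\phi$ for $\bar\phi=\min(\phi_s,\beta)$. Truncation preserves order and shrinks differences, so
\[
 \norm{\nabla_s\bar\phi}^2\le\bar\phi^\top L_s\phi_s\le\bar\phi^\top A_s\phi_s=\bar\phi(u)\le\beta.
\]
The same two bounds hold for $v$. Adding the five errors gives (i).

(ii) We have $\norm{\psi_\nu}^2\le\phi_s^\top L_s\phi_s\le\phi_s(u)\le1/\gamma$.
Every edge in the support of $\psi_\nu$ has an end $y$ with $\phi_s(y)>\beta$. By~\eqref{eq:mass} there are at most $1/(\gamma\beta)$ such edges.

For the last claim, fix $y$. It suffices to bound the number of $u$ for which $A_s^{-1}(u,y)>\beta$ at some time $s$.
Split time into at most $1+4/(\beta\gamma)^2$ intervals on each of which $A_s^{-1}(y,y)$ varies by at most $\beta^2\gamma/4$.
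If $s$ lies in an interval starting at $s_0$, then $P=A_{s_0}^{-1}-A_s^{-1}$ is positive semidefinite, so $P(u,y)^2\le P(u,u)P(y,y)\le\beta^2/4$.
Thus $A_s^{-1}(u,y)>\beta$ implies $\phi_{y,s_0}(u)>\beta/2$. By~\eqref{eq:mass} this holds for at most $2/(\gamma\beta)$ vertices $u$.

(iii) If $\psi_{u,e}\ne0$, then $\phi_s(u)>\beta$ by~\eqref{eq:mass}. The definition of a version gives $\phi_e(u)>\beta$, and so $D_e(u)\le1/(\gamma\beta)=\Lambda_j^{10}$.
The degree of $u$ grows whenever $u$ is a center, so the second claim follows from (ii).
\end{proof}

\subsection{Windows and Atoms}\label{sec:windows}
Put $c_1=3c_0+11$, $K_j=\Lambda_j^{c_1}$ and $P_j=\Lambda_j^{12}K_j$.
Each $j$-version has a \emph{window}, which is a set of hyperedges that starts empty and is \emph{full} when it has $K_j$ members.

When a tame hyperedge $e$ arrives, the \emph{level} of a pair $(u,e)$ with $u\in e$ is the least $j$ such that the window of the current $j$-version of $u$ is not full. It exists because $K_J>2m_*$.
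The center $c_e$ is a vertex of $e$ of maximum level.
For each $j$ we select $P_j$ pairs $(u,e)$ of level $j$, or all of them if there are fewer.
These pairs are called \emph{listed}, and $e$ is added to the windows of the corresponding $j$-versions.
We declare $e$ \emph{regular} if it is tame and all its pairs are listed.

A tame irregular hyperedge makes $P_j$ window entries at some level $j$, and there are at most $(n+1)\Lambda_j^{11}K_j$ entries at that level in total.
So the number of tame irregular hyperedges is at most $\sum_j(n+1)/\Lambda_j=O(\lambda n)$.
With Lemma~\ref{lem:tame}, this proves Lemma~\ref{lem:encoding}(a) for large $C_0$.
Indeed, after the initial parallel edges in the second statement of (a), all resistances are at most $\lambda$.

We record two facts. If the window of $\nu$ is full, then that of $\nu^-$ was filled earlier. Also,
\begin{equation}\label{eq:listed}
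 \text{each vertex and each hyperedge is in }\Lambda_j^{O(1)}\text{ listed pairs of level at most }j.
\end{equation}

The \emph{$j$-atoms} are the following vectors, counted with multiplicity and ordered by their time of creation, with ties broken arbitrarily.
\begin{itemize}
\item For each listed pair $(u,e)$ of level at most $j$, the vector $g^j_{u,e}=\Delta^j_{u,e}-\Delta^j_{c_e,e}$, created at time $e$.
\item For each $j$-version $\nu$ whose window becomes full, the vector $g_\nu=\Delta_\nu$, created at that time.
\end{itemize}

\begin{lemma}\label{lem:atoms}
Every $j$-atom has norm at most $\sigma_j=10\Lambda_j^{-1/2}$ and support size at most $S_j=\Lambda_j^{O(1)}$. Each coordinate is in the support of $\Lambda_j^{O(1)}$ $j$-atoms.
\end{lemma}
\begin{proof}
The claims about supports follow from Lemma~\ref{lem:flows}(ii), (iii) and~\eqref{eq:listed}.
The norm of $g^j_{u,e}$ is bounded by Lemma~\ref{lem:flows}(i).
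For $g_\nu$, Lemma~\ref{lem:flows}(ii) and (iii) show that the support of $\Delta^j_{c_e,e}$ meets that of $\Delta_\nu$ for at most $4\Lambda_j^{2c_0+10}<K_j$ tame hyperedges $e$.
So the supports are disjoint for some $e$ in the window of $\nu$. For this $e$ we have $\norm{\Delta_\nu}\le\norm{\Delta_\nu-\Delta^j_{c_e,e}}\le\sigma_j$.
\end{proof}

\subsection{The Circuit}
Every node has a level. Nodes of level $j$ have price $\Lambda_j^{-c_2}$, and inputs of level $j$ have rate $\Lambda_j^{-4c_2}$.
The inputs of level $j$ are
\begin{itemize}
\item an input $X^j_f$ for each auxiliary edge $f$;
\item an input $X_g$ for each $j$-atom $g$;
\item a \emph{flag} for each $j$-version with a full window.
\end{itemize}
Put $h_j=\theta_j/\sigma_j$. The other nodes are listed below, with their values when awake.
Their parents are the nodes that occur in the formulas, unless stated otherwise. All arcs are waking except those named in item 3.
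\begin{enumerate}
\item For each $j$-atom $g$, a node of level $j$ with value
\[
 \hat g=\Big\langle g,\ h_j\sum_fX^j_f\chi_f+\frac{h_j}{\sigma_j}\sum_{g'}X_{g'}g'\Big\rangle.
\]
Here $f$ ranges over the support of $g$, and $g'$ ranges over the $j$-atoms up to and including $g$ whose support meets that of $g$.
\item For each listed pair $(u,e)$ of level $\ell$ and each $j$ with $\ell\le j\le J$, a node of level $j$ with value
\[
 Y^j_{u,e}=\big[Y^{j+1}_{u,e}+\hat g^j_{u,e}\big]_{4\theta_j},\qquad\text{where }Y^{J+1}_{u,e}=0.
\]
\item For each $j$-version $\nu$ of a vertex $u$ with a full window, a node of level $j$ with value
\[
 \Xi_\nu=\hat g_\nu+\Xi_{\nu^-}.
\]
The arc from $\Xi_{\nu^-}$ is passive, and this term is absent for $j=0$.
The node also receives waking arcs from $Y^{j+1}_{u,e}$ for each $e$ in its window, and from the flag of each $j$-version that was filled no later than $\nu$ and whose window meets that of $\nu$. This includes its own flag.
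\item For each regular $e$ and each pair $(u,e)$, of level $\ell$ say, a node of level $\ell$ with value
\[
 Z_{u,e}=\big[Y^\ell_{u,e}+\Xi_\nu-\Xi_{\nu'}\big]_{16}.
\]
Here $\nu$ and $\nu'$ are the current $(\ell-1)$-versions of $u$ and $c_e$, and these terms are absent for $\ell=0$. Both windows are full, because the center has maximum level.
\item For each regular $e$, the output $\hat N_e=\max_{u\in e}Z_{u,e}-\min_{u\in e}Z_{u,e}$, of level $0$.
\end{enumerate}
Each node is added when its edge, atom, pair or full window appears. Its parents exist by then, so this is a growing circuit, and it can be built in polynomial time.

We check~\eqref{eq:price}. By Lemma~\ref{lem:atoms} and~\eqref{eq:listed}, the key of a node of level $j$ of types 1--3 contains no input of level below $j$, and $\Lambda_i^{O(1)}$ inputs of each level $i\ge j$.
The same holds for type 4 with $j-1$ in place of $j$.
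An input of level $i$ reaches $\hat N_e$ only through nodes $Z_{u,e}$ of level at most $i+1$, and there are $\Lambda_i^{O(1)}$ of these. So the key of $\hat N_e$ also has $\Lambda_i^{O(1)}$ inputs of each level $i$.
A node $\Xi_\nu$ of level $j$ has $\Lambda_j^{O(1)}$ passive neighbours, all of type 3 and of level $j\pm1$.
Thus for every node of level $j$, the sum of the rates in~\eqref{eq:price} is at most
\[
 \sum_{i\ge\max(j-1,0)}\Lambda_i^{O(1)-4c_2}\le\Lambda_j^{O(1)-2c_2}.
\]
This gives~\eqref{eq:price} for large $c_2$. The price of the outputs is $\lambda^{c_2}\le\lambda^2$.

\subsection{Encoding a Vector}
For tame $e$ and $u\in e$, define
\[
 y_{u,e}=\ip{\psi^J_{u,e}-\psi^J_{c_e,e}}z,\qquad
 y^j_{u,e}=y_{u,e}-\ip{\psi^{j-1}_{u,e}-\psi^{j-1}_{c_e,e}}z,\qquad
 N'_e=\max_{u\in e}y_{u,e}-\min_{u\in e}y_{u,e}.
\]
Then $|y_{u,e}|\le N'_e$ and $y^{J+1}_{u,e}=0$. For a listed pair of level at most $j$ we have $y^j_{u,e}=y^{j+1}_{u,e}+\ip{g^j_{u,e}}z$.
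By Lemma~\ref{lem:flows}(i),
\[
 \sum_{e\text{ tame}}(N'_e-N_e(x))^2\le2m_*\cdot100\Lambda_{J+1}^{-1}Q=O(\lambda)Q.
\]
In particular $\sum_eN_e'^2=O(Q)$.

We now define an assignment $X(x)$, and we put $X_\rho=X(x/\rho)$. All the quantities above are homogeneous in $x$, so it suffices to check the accuracy for $\rho=1$.

\paragraph{Edge and atom inputs.}
Fix $j$ and drop it from the notation.
Let $z'$ be $z$ with the entries of absolute value less than $h/\sqrt S$ replaced by zero. Then $|\ip g{z-z'}|\le\sigma h=\theta$ for every $j$-atom $g$.
Let $X_f$ be $z_f/h$ rounded toward zero, and start with $\hat z=h\sum_fX_f\chi_f$.
Go through the $j$-atoms $g$ in order. While $|\ip g{z'-\hat z}|>\theta$, add $\pm(h/\sigma)g$ to $\hat z$, with the sign of this inner product.
Let $X_g$ be the signed number of steps made for $g$. The node $\hat g$ computes $\ip g{\hat z}$ as it stands after these steps, so
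\begin{equation}\label{eq:atom-error}
 |\hat g-\ip gz|\le2\theta_j.
\end{equation}
Each step lowers $\norm{z'-\hat z}^2$ by at least $2h\theta/\sigma-h^2=h^2$. Therefore
\[
 \sum_f|X_f|+\sum_g|X_g|\le\sum_f\Gamma(|z_f|/h),\qquad\Gamma(t)=\lfloor t\rfloor+\min(t^2,1)\,\one[t\ge S^{-1/2}].
\]

\paragraph{Flags.}
Call a tame $e$ \emph{$j$-hot} if $N'_e\ge\theta_j$ or $|\ip{\psi^j_{c_e,e}}z|\ge\theta_j$.
Go through the $j$-versions whose windows are full and contain only $j$-hot hyperedges, in the order in which they were filled.
Set the flag of such a version to $1$ if its window is disjoint from those of the versions flagged so far. All other flags are $0$.
Then $\Xi_\nu$ is awake for every such version $\nu$, and the number of nonzero flags is at most the number of $j$-hot hyperedges divided by $K_j$.

\paragraph{Accuracy.}
By downward induction on $j$ and~\eqref{eq:atom-error}, the number being thresholded in $Y^j_{u,e}$ is within $7\theta_{j+1}+2\theta_j\le3\theta_j$ of $y^j_{u,e}$. Hence
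\begin{equation}\label{eq:Y}
 |Y^j_{u,e}-y^j_{u,e}|\le7\theta_j,\qquad Y^j_{u,e}\ne0\ \Longrightarrow\ |y^j_{u,e}|\ge\theta_j.
\end{equation}
Let $\nu$ be a $j$-version of $u$ with a full window.
If $\Xi_\nu$ is not awake, then some $e$ in its window is not $j$-hot, and $Y^{j+1}_{u,e}=0$. So
\[
 |\ip{\psi_\nu}z|=\big|y_{u,e}-y^{j+1}_{u,e}+\ip{\psi^j_{c_e,e}}z\big|\le3\theta_j.
\]
If $\Xi_\nu$ is awake, then its error as an estimate of $\ip{\psi_\nu}z$ exceeds that of $\Xi_{\nu^-}$ by at most $2\theta_j$.
By upward induction, $|\Xi_\nu-\ip{\psi_\nu}z|\le3+2\sum_{i\ge1}\theta_i\le4$ in all cases.

It follows that the number being thresholded in $Z_{u,e}$ is within $7+4+4=15$ of $y_{u,e}$.
So $|Z_{u,e}-y_{u,e}|\le31$, and $Z_{u,e}\ne0$ implies $|y_{u,e}|\ge1$.
Thus $|\hat N_e-N'_e|\le62$, and $\hat N_e$ is awake only if $N'_e\ge1$. These are the first two assertions about $X_\rho$ in Lemma~\ref{lem:encoding}(b).

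\subsection{Bounding the Cost}
We first bound the inputs. Splitting the sum at $\rho=t$ shows that $\sum_\rho\rho^2\Gamma(t/\rho)=O(t^2\log(2S))$.
Also, by Lemma~\ref{lem:flows}(ii) and (iii),
\[
 \sum_{e\text{ tame}}\ip{\psi^j_{c_e,e}}z^2\le\Lambda_j^{3c_0+10}\norm z^2\le K_jQ/\Lambda_j.
\]
We use the first bound for the edge and atom inputs, and the second with~\eqref{eq:dyadic} for the flags. Since $h_j^{-2}=100^{j+1}/\Lambda_j$, we obtain
\begin{equation}\label{eq:inputs}
 \sum_\rho\rho^2\sum_{\sigma\text{ of level }j}|(X_\rho)_\sigma|=O\big(100^j\Lambda_j^{-1}\log\Lambda_j\big)\,Q.
\end{equation}

Next we count the awake nodes. Call a set of nodes depending on $\rho$ \emph{$j$-small} if its size $M_\rho$ satisfies $\sum_\rho\rho^2M_\rho\le\Lambda_j^{O(1)}Q$.
We claim that the nodes of level $j$ that are awake under $X_\rho$ form a $j$-small set.
\begin{itemize}
\item For inputs this follows from~\eqref{eq:inputs}. Each input of level $j$ has $\Lambda_j^{O(1)}$ children, so the claim also holds for type 1.
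\item By Lemma~\ref{lem:flows}(ii), (iii) and~\eqref{eq:listed}, the sum of $(y^j_{u,e})^2$ over the listed pairs of level at most $j$ is at most $\Lambda_j^{O(1)}Q$.
By~\eqref{eq:Y} and~\eqref{eq:dyadic}, the nonzero nodes $Y^j_{u,e}$ form a $j$-small set.
An awake node of level $j$ and type 2 or 3 is a child of a nonzero flag, a nonzero node of type 1, or a nonzero node $Y^{j+1}_{u,e}$.
Each of these has $\Lambda_j^{O(1)}$ children, which gives the claim for types 2 and 3.
\item An awake node $Z_{u,e}$ of level $j$ is a child of a nonzero $Y^j_{u,e}$, or of a nonzero $\Xi_\nu$ of level $j-1$.
By~\eqref{eq:listed}, $\Xi_\nu$ has $\Lambda_j^{O(1)}$ such children with $\nu$ a version of $u$.
If $\nu$ is a version of $c_e$ and $\Xi_\nu\ne0$, then $\psi^i_{c_e,e}\ne0$ for some $i<j$, since zero atoms are decoded as zero.
By Lemma~\ref{lem:flows}(iii) this happens for at most $\Lambda_j^{10}$ hyperedges with a given center, and each has at most $P_j$ such children. This gives the claim for type 4.
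\item The output $\hat N_e$ is awake only if $N'_e\ge\rho$, so~\eqref{eq:dyadic} gives the claim for type 5.
\end{itemize}
A unit of input at level $j$ costs $4c_2\log\Lambda_j$, and an awake node at that level costs $\Lambda_j^{-c_2}$. For large $c_2$ and small $\lambda$ we conclude that
\[
 \sum_\rho\rho^2\omega(X_\rho)\le\sum_{j=0}^J\Big(O\big(100^j\Lambda_j^{-1}\log^2\Lambda_j\big)+\Lambda_j^{O(1)-c_2}\Big)Q=O(\lambda\log^2(1/\lambda))\,Q.
\]
This completes the proof of Lemma~\ref{lem:encoding}. \qed

\end{document}
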